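\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\eps}{\epsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Perfect Reeb flows and the HZ-conjecture]{Perfect Reeb flows and the contact Hofer--Zehnder conjecture}
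\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-degenerate perfect Reeb flow on the standard contact sphere $S^{2n-1}$ has exactly $n$ simple closed orbits, with the actions and indices of an irrational ellipsoid. We also prove the contact Hofer--Zehnder conjecture ($n$ or infinitely many simple closed orbits) in every dimension for non-degenerate flows with no closed orbit of Conley--Zehnder index $n$. This includes all non-degenerate dynamically convex flows. For a possibly degenerate dynamically convex flow with finitely many simple closed orbits, exactly $n$ of them are detected by symplectic homology. The main new tool is a Maurer--Cartan deformation of the filtered symplectic chain complex, which stands in for a torus symmetry of the flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
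This paper concerns upper bounds on the number of simple closed orbits of Reeb flows on the standard contact sphere $S^{2n-1}$, $n\geq 2$. According to the \emph{contact HZ-conjecture}, stated by G\"urel in \cite{Gu}, this number is either $n$ or infinite. For $n=2$ the conjecture is a theorem; see \cite{CGHHL}.

The first upper bounds in higher dimensions were obtained in \cite{Gu} for \emph{perfect} flows, i.e., non-degenerate flows whose contact homology differential is zero. For such a flow the ratio of the mean index to the action does not depend on the orbit, and at most $n$ simple orbits are even. The odd orbits were controlled only under a non-resonance condition, and it was left open whether their number is finite. Abreu and Macarini \cite{AM} showed that there are exactly $n$ simple orbits when the indices of all closed orbits have the same parity, a hypothesis which excludes odd orbits from the start.

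The strongest results to date are due to \c Cineli, Ginzburg and G\"urel, and concern dynamically convex flows with finitely many simple closed orbits. They proved in \cite{CGG1} that the filtered symplectic homology is then one-dimensional and that there are at least $n$ simple orbits. In the non-degenerate case they showed that exactly $n$ simple orbits are even, and that there are no others if the hypersurface is centrally symmetric. Without symmetry, the best known bound for $n\geq 3$ is $2n-3$, \cite{CGG3}, which settles the non-degenerate dynamically convex case on $S^5$. It is also shown in \cite{CGG3} that, for every $n>3$, the known constraints on the indices admit formal solutions with an extra odd orbit.

Here we rule out the extra orbits in all dimensions, using the chain-level Batalin--Vilkovisky (BV) structure of symplectic homology. In the non-degenerate case we also replace dynamical convexity by the absence of orbits of one particular index, and we prove that perfect flows have finitely many simple orbits.

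We do not prove the conjecture in full. Among non-degenerate flows, the case left open is that of a flow with a good closed orbit of index $n$. For degenerate flows we need dynamical convexity, and we count only the orbits that symplectic homology detects.

\subsection{Main results}
Let $\alpha$ be a contact form on $(S^{2n-1},\xi_{std})$. We regard it as the restriction of the Liouville form to the boundary of a star-shaped domain $W\subset\R^{2n}$. The action, the Conley--Zehnder index and the mean index of a closed orbit $z$ are denoted by $\A(z)$, $\mu(z)$ and $\hmu(z)$. Even, odd, good and bad orbits are recalled in Section \ref{sec:prelim}.

In place of contact homology we use positive $S^1$-equivariant symplectic homology over $\Q$. For non-degenerate $\alpha$ it is the homology of a complex generated by the good orbits, and it is $\Q$ in the Conley--Zehnder degrees $n+1,n+3,\dots$ and zero otherwise; see \cite{BO,GG,GH}.

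\begin{Definition}
A non-degenerate form $\alpha$ is \emph{perfect} if the differential of this complex is zero. Equivalently, $\mu(z)\equiv n+1 \pmod 2$ for every good orbit $z$.
\end{Definition}

Our first theorem extends to all dimensions the description of the actions and indices of perfect flows on $S^3$ given in \cite{BCE}. Below, $\SH^t$ is the filtered symplectic homology of $W$.

\begin{Theorem}\label{thm:main}
For a non-degenerate contact form $\alpha$ on $(S^{2n-1},\xi_{std})$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is perfect.
\item[(ii)] $\alpha$ has finitely many simple closed orbits and no good closed orbit of index $n$.
\item[(iii)] $\alpha$ has exactly $n$ simple closed orbits $x_1,\dots,x_n$. They are even, their actions $a_1,\dots,a_n$ are pairwise incommensurable, and
\[
\mu(x_i^k)=n-1+2\sum_{j=1}^n\fl{ka_i/a_j}\quad\text{for all $i$ and $k$.}
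\]
\item[(iv)] $\dim\SH^t(\Q)=1$ for all $t>0$.
\end{itemize}
\end{Theorem}

The implication (i)$\Rightarrow$(iii) sharpens \cite[Cor.\ 1.6]{Gu} and answers the finiteness question of \cite[Rmk.\ 1.9]{Gu} for the sphere. The implication (iv)$\Rightarrow$(iii) confirms the non-degenerate case of a conjecture from \cite[Sec.\ 1.2]{CGG1}. Recall that $\alpha$ is \emph{dynamically convex} if every closed orbit has index at least $n+1$, where the lower semicontinuous index is used for degenerate orbits. From (ii)$\Rightarrow$(iii) we obtain

\begin{Corollary}\label{cor:HZ}
A non-degenerate Reeb flow on $(S^{2n-1},\xi_{std})$ with no good closed orbit of index $n$ has either exactly $n$ or infinitely many simple closed orbits. In particular, this holds for every non-degenerate dynamically convex flow.
\end{Corollary}

The heart of the proof does not need non-degeneracy. Call an isolated closed orbit $z$ \emph{visible} if its local symplectic homology $\SH(z)$ with integer coefficients is non-zero. All non-degenerate orbits, good or bad, are visible.

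\begin{Theorem}\label{thm:visible}
Let $\alpha$ be dynamically convex, possibly degenerate, with finitely many simple closed orbits. Then there are closed orbits $y_1,\dots,y_n$ with pairwise incommensurable actions $a_1,\dots,a_n$ such that the visible orbits are precisely the iterates $y_i^k$, $k\in\N$. Moreover, $\SH(y_i^k)\cong\Z\oplus\Z$. Over every field, the graded barcode of $W$ is that of the ellipsoid whose simple orbits have actions $a_1,\dots,a_n$.
\end{Theorem}

Thus exactly $n$ simple orbits have a visible iterate. This is a contact counterpart of Shelukhin's theorem \cite{Sh} on Hamiltonian diffeomorphisms, where fixed points are also counted homologically.

\subsection{Examples}
Two examples explain the plan of the proofs.

\begin{Example}[Ellipsoids]\label{ex:ell}
For an irrational ellipsoid, $\SH^t$ has rank one, and its degree increases by two whenever $t$ passes the action of a closed orbit. The continuation map across this value is zero. In the torus-equivariant theory, however, it is multiplication by the weight of the coordinate line containing the orbit. Hence the continuation map from small action to $t$ is multiplication by a product $\Phi_t$ of linear forms, and the pair-of-pants product forces $\Phi_s\Phi_t$ to divide $\Phi_{s+t}$. This is the familiar pattern of Coulomb branch algebras; cf.\ \cite{BFN,Te}.
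\end{Example}

The flows of Theorem \ref{thm:visible} need not have a torus symmetry; they can be ergodic, \cite{Ka}. Nevertheless, we recover the polynomials $\Phi_t$ by deforming the Floer complex by the generators of $\SH^\tau$ at times $\tau$ when all orbits nearly close up. Divisibility then shows that the orbit counting function is superadditive \emph{separately} for each commensurability class of actions.

\begin{Example}[Period doubling]\label{ex:odd}
An odd simple orbit of action $a$ has $\fl{t/2a+1/2}$ good iterates of action at most $t$. This function is not superadditive, which is why an odd orbit cannot occur by itself in its class. On the other hand,
\[
\sum_{j\geq0}\fl{t/(2^{j+1}a)+1/2}=\fl{t/a}.
\]
Thus a count of good orbits cannot distinguish an infinite cascade of odd orbits from one even orbit. To exclude such cascades for perfect flows we use coefficients in $\F_2$.
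\end{Example}

Maurer--Cartan deformations of symplectic homology have been used before to describe compactifications of Liouville domains; see \cite{BES} and the references there. The combination of the Smith inequality with a bound on the length of bars goes back to \cite{Sh} and, for Reeb flows, to \cite{CGG1}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Indices}
Suppose that $\alpha$ is non-degenerate and $x$ is a simple orbit. There are an integer $r_x$ and at most $n-1$ irrational numbers $\theta_{x,j}\in(0,1)$ such that
\begin{equation}\label{eq:iter}
\mu(x^k)=kr_x+\sum_j\big(2\fl{k\theta_{x,j}}+1\big),\qquad
\hmu(x^k)=k\Big(r_x+2\sum_j\theta_{x,j}\Big);
\end{equation}
see \cite{Lo}. In particular,
\begin{equation}\label{eq:mean}
|\mu(z)-\hmu(z)|\leq n-1
\end{equation}
for all closed orbits $z$. The orbit $x$ is \emph{even} or \emph{odd} according to the parity of $r_x$. (Odd orbits are called alternating in \cite{CGG1,CGG3}.) Even iterates of odd orbits are \emph{bad} and all other orbits are \emph{good}. We put $|z|=\mu(z)-n$.

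\subsection{Symplectic homology}
We follow \cite{CGG1}, except that all degrees are lowered by $n$. For the standard facts in this subsection see also \cite{Ab,BO,CO,GG,GH}. Coefficients are in $\Z$ unless indicated otherwise.

A number $t>0$ is \emph{regular} if it is not the action of a closed orbit. For regular $s<t$ there is a long exact sequence of finitely generated groups
\begin{equation}\label{eq:les}
\cdots\to\SH^s\xrightarrow{\ \kappa\ }\SH^t\to\SH^{(s,t)}\xrightarrow{\ \partial\ }\SH^s\to\cdots,
\end{equation}
where $\kappa$ is the continuation map. It is compatible with the BV operator $\Delta$, of degree one, and with the pair-of-pants products
\[
\SH^\tau\otimes\SH^t\to\SH^{\tau+t},\qquad
\SH^\tau\otimes\SH^{(s,t)}\to\SH^{(\tau+s,\tau+t)},
\]
of degree zero. For small $\delta>0$, the group $\SH^\delta=\Z$ is generated by the unit, and multiplication by the unit is the continuation map. There is a constant $B$ such that, over every field, all bars of the persistence module $\SH^t$ have length at most $B$; see \cite{GS,CGG1}.

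The $S^1$-equivariant homology $\CH^{(s,t)}$ is related to $\SH^{(s,t)}$ by the Gysin sequence. It is also the limit of a spectral sequence which starts with $\SH^{(s,t)}\otimes H_*(\mathbb{CP}^\infty)$ and has first differential $\Delta$.

If the orbits with action in $(s,t)$ are isolated and all have the same action, then $\SH^{(s,t)}$ and $\CH^{(s,t)}$ are the direct sums of the local homologies $\SH(z)$ and $\CH(z)$, and $\Delta$ preserves the splitting. Let $z$ be non-degenerate of multiplicity $k$.
\begin{itemize}
\item If $z$ is good, then $\SH(z)$ is free on classes $\check z$ and $\hat z$ of degrees $|z|$ and $|z|+1$, with $\Delta\check z=\pm k\hat z$. Also $\CH_*(z)=H_{*-|z|}(\Z/k;\Z)$.
\item If $z$ is bad, then $\SH(z)=\Z/2$ in degree $|z|$, and $\CH(z)$ is $\Z/2$ in the degrees $|z|,|z|+2,\dots$ and zero otherwise.
\end{itemize}
For any isolated orbit $z$, the group $\CH_j(z;\Q)$ vanishes unless
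\begin{equation}\label{eq:supp}
|j+n-\hmu(z)|\leq n-1.
\end{equation}
We call $z$ \emph{$\Q$-visible} if $\SH(z;\Q)\neq0$. We denote by $N(t)$ the number of $\Q$-visible orbits of action at most $t$.

\begin{Theorem}[{\cite[Thms.\ C and E, Cor.\ D, Sec.\ 4.1.1]{CGG1}}]\label{thm:CGG}
Let $\alpha$ be dynamically convex with finitely many simple closed orbits.
\begin{itemize}
\item[(a)] $\dim\SH^t(\F)=1$ for every field $\F$ and all $t>0$. For regular $t$, the space $\SH^t(\Q)$ lies in degree $2N(t)$.
\item[(b)] The $\Q$-visible orbits have distinct actions. For the $j$th such orbit $z$, in the order of increasing action, $\CH(z;\Q)=\Q$ in degree $2j-1$.
\item[(c)] At least $n$ simple orbits have a $\Q$-visible iterate.
\end{itemize}
\end{Theorem}

\subsection{Equivariant powers}
Let $p$ be an odd prime and let $pt$ be regular. Then $\SH^t(\F_p)$ and $\SH^{pt}(\F_p)$ are the Floer homologies of a Hamiltonian map $\varphi$ of slope $t$ and of $\varphi^p$. Shelukhin and Zhao \cite[Thm.\ 1]{SZ}, extending \cite{Se}, construct a $\Z/p$-equivariant refinement
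\[
\mathcal P\colon H^*\big(\Z/p;CF(\varphi)^{\otimes p}\big)\to HF^*_{\Z/p}(\varphi^p)
\]
of the $p$-fold product. They prove that $\mathcal P$ becomes an isomorphism when the degree-two generator $u$ of $H^*(\Z/p;\F_p)=\F_p[u]\langle\theta\rangle$ is inverted. Both sides then have dimension $2\dim\SH^t(\F_p)$ over $\F_p((u))$. We need two consequences.

\begin{Lemma}\label{lem:SZ}
\emph{(a)} We have $\dim\SH^t(\F_p)\leq\dim\SH^{pt}(\F_p)$. If equality holds, then $\Delta=0$ on $\SH^{pt}(\F_p)$.

\emph{(b)} Suppose that both spaces are one-dimensional, of degrees $j$ and $pj$. Then $e^p\neq0$ for a generator $e$ of $\SH^t(\F_p)$.
\end{Lemma}

\begin{proof}
The group $\Z/p$ acts as a subgroup of the circle of loop rotations. Hence it acts trivially on homology, and the spectral sequence for the localized equivariant homology starts with $\SH^{pt}(\F_p)\otimes\F_p((u))\langle\theta\rangle$. Its first differential, pulled back from $BS^1$, is $u\Delta$. Therefore
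\[
\dim\SH^t(\F_p)\leq\dim\SH^{pt}(\F_p)-2\operatorname{rk}\Delta,
\]
which gives (a).

In (b), both sides of $\mathcal P$ are free of rank one over $H^*(\Z/p;\F_p)$. The class $e^{\otimes p}$ is not $u$-torsion, so $\mathcal P(e^{\otimes p})\neq0$. By assumption this class has the degree of the generator of the target. It therefore remains non-zero when equivariance is forgotten, and it then becomes $e^p$.
\end{proof}

\subsection{The chain-level BV structure}
A dg BV algebra is a graded commutative dg algebra, not necessarily unital, with an operator $\Delta$ of degree one such that $\Delta^2=d\Delta+\Delta d=0$ and the bracket
\[
\{a,b\}=(-1)^{|a|}\big(\Delta(ab)-\Delta(a)b\big)-a\Delta(b)
\]
is a derivation in each variable. The bracket makes the shifted complex a dg Lie algebra. The next statement combines the theorem of Abouzaid, Groman and Varolgunes \cite{AGV} with formality.

\begin{Proposition}\label{prop:BV}
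There is a dg BV algebra over $\R$ with an increasing family of subcomplexes $F_t$ such that $F_sF_t\subset F_{s+t}$, $\Delta F_t\subset F_t$ and, for regular $s<t$,
\[
H(F_t)\cong\SH^t(\R),\qquad H(F_t/F_s)\cong\SH^{(s,t)}(\R).
\]
These isomorphisms are compatible with \eqref{eq:les}, the products and $\Delta$.
\end{Proposition}

\begin{proof}
We apply \cite[Thms.\ 1.4, 1.8 and 1.9]{AGV}, in the version for geometrically bounded manifolds given in the appendix there, to $W\subset\R^{2n}$. We get a complete torsion-free complex over the Novikov ring in a variable $T$, with an action of the chain operad of framed genus zero curves. This operad is equivalent to the framed little discs operad. The complex is quasi-isomorphic to the completed Floer telescope of $W$, and the action induces the usual product and BV operator.

The complex is the completion of a free module with generators $\gamma$ labelled by Hamiltonian orbits. All structure maps, including the comparison with the telescope, weight a Floer solution by $T$ raised to its topological energy. Since $\R^{2n}$ is exact, this energy is the sum of the Hamiltonian actions of the inputs minus the action of the output. Give $T^a\gamma$ the weight $a+(\text{action of }\gamma)$. Then all maps preserve the total weight.

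Let $F_t$ be the part of weight $t$; it is a retract of the whole complex. Multiplication by $T^{t-s}$ embeds $F_s$ in $F_t$. For the telescope of admissible Hamiltonians, $F_t$ is the usual subcomplex of action at most $t$. Hence $\bigoplus_tF_t$ is an algebra over the operad, with the required homology, in the category of weight-graded modules over $\R[T^a: a\geq0]$. It is torsion-free, and hence flat, over this ring.

The homology of the operad is the BV operad, \cite{Ge}, and the two are connected over $\R$ by a zigzag of quasi-isomorphisms inducing the identity on homology, \cite{GiS,Sev}. Along an arrow $P\to P'$ of the zigzag we either restrict the algebra structure or replace a $P$-algebra $F$ by the bar construction $B(P',P,F)$. In characteristic zero, the maps
\[
F\leftarrow B(P,P,F)\to B(P',P,F)
\]
are quasi-isomorphisms in each weight, compatible with the operations on homology, and all three modules are flat. We end with a torsion-free weight-graded dg BV algebra. Its weight spaces are the required subcomplexes.
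\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:visible}}
In this subsection $\alpha$ is dynamically convex and has finitely many simple closed orbits. By Theorem \ref{thm:CGG}(a) and the universal coefficient theorem, for regular $t$,
\[
\SH^t=\Z e_t,\qquad\deg e_t=2N(t).
\]
We call the action of a $\Q$-visible orbit a \emph{wall}.

Let $c$ be the action of a closed orbit, and let $U_c=\SH^{(c-\eps,c+\eps)}$ for small $\eps>0$. By \eqref{eq:les} there are two possibilities, and in each we define an integer $m(c)$.
\begin{itemize}
\item If $c$ is a wall, then $U_c$ is free on an odd class $\eta$ and an even class $\hat\eta$, where $\partial\eta=e_{c-\eps}$ and $\hat\eta$ is the image of $e_{c+\eps}$. We write $\Delta\eta=m(c)\hat\eta$.
\item If $c$ is not a wall, then $\kappa e_{c-\eps}=m(c)e_{c+\eps}$ with $m(c)\neq0$, and $U_c=\Z/m(c)$ in even degree.
\end{itemize}

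\subsubsection{Torsion in local homology}
For a closed orbit $z$, the groups $\CH_j(z)$ are finite for large $j$ by \eqref{eq:supp}, and $2$-periodic for large $j$ by the Gysin sequence. Set
\[
\chi(z)=\sum_j(-1)^{j+1}\dim\CH_j(z;\Q),\qquad
h(z)=\frac{\#\CH_{2j}(z)}{\#\CH_{2j+1}(z)}\quad(j\gg0).
\]
The Euler characteristic $\chi$ is additive in long exact sequences. The Herbrand quotient $h$ is multiplicative, since in large degrees these sequences are periodic of length six. The formula for $\chi$ in the next lemma is essentially from \cite{GGo}.

\begin{Lemma}\label{lem:Dold}
For every simple orbit $x$ there are integers $b_d(x)$, $d\in\N$, only finitely many of them non-zero, such that for all $k$
\[
\chi(x^k)=\sum_{d|k}b_d(x),\qquad h(x^k)=\prod_{d|k}(k/d)^{b_d(x)}.
\]
\end{Lemma}

\begin{proof}
Let $\iota(k)$ be the fixed point index of the $k$th iterate of the Poincar\'e map of $x$. Following \cite{Do}, define $b_d=b_d(x)$ by $\iota(k)=\sum_{d|k}d\,b_d$.

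Fix $k$ and perturb $\alpha$ slightly to a non-degenerate form. Then $x^k$ splits into orbits $v^{k/d}$, where $d|k$ and $v$ is a simple orbit winding $d$ times around $x$. Let $\sigma=-(-1)^{|v|}$ be the fixed point index of $v$. The index of $v^j$ is $\sigma$ if $v^j$ is good and $-\sigma$ if it is bad. Hence $v$ contributes $\sigma$ to $b_d$. If $v$ is odd and $2d|k$, it also contributes $-\sigma$ to $b_{2d}$. In particular, the $b_d$ are integers.

If $v^{k/d}$ is good, it has $\chi=\sigma$ and $h=(k/d)^\sigma$. If it is bad, it has $\chi=0$ and $h=2^\sigma=(k/d)^\sigma(k/2d)^{-\sigma}$. Both formulas now follow from the action filtration of the perturbed local complex.

Finally, the sequence $\iota(k)$ is bounded, \cite{SS}. By M\"obius inversion, $|d\,b_d|$ is at most a constant times the number of divisors of $d$. Thus $b_d=0$ for large $d$.
\end{proof}

For $\rho>0$, let $b_\rho$ be the sum of the $b_d(x)$ over all pairs $(x,d)$ with $d\A(x)=\rho$. From now on $\rho$ ranges over the finitely many numbers with $b_\rho\neq0$, and $\rho|c$ means that $c/\rho\in\N$.

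By Theorem \ref{thm:CGG}(b), the sum of $\chi(z)$ over the orbits of action $c$ is $1$ if $c$ is a wall and $0$ otherwise. The spectral sequence starting with $U_c\otimes H_*(\mathbb{CP}^\infty)$ shows that, in both cases, the equivariant homology in large degrees is $\Z/m(c)$ in even degrees and zero in odd degrees. Therefore
\begin{equation}\label{eq:m}
\sum_{\rho|c}b_\rho=\begin{cases}1&\text{if $c$ is a wall,}\\0&\text{otherwise,}\end{cases}
\qquad\quad |m(c)|=\prod_{\rho|c}(c/\rho)^{b_\rho}.
\end{equation}

Split the numbers $\rho$ into commensurability classes, labelled $i=1,\dots,r$. Then $N=N_1+\dots+N_r$, where
\[
N_i(t)=\sum_{\rho\text{ in class }i}b_\rho\fl{t/\rho}
\]
counts the walls in the $i$th class. Each class contains a wall, namely its smallest $\rho$. Fix a common multiple $L_i$ of the numbers $\rho$ in class $i$. Then $N_i(t+L_i)=N_i(t)+N_i(L_i)$. Let $M$ be the product of all the integers $L_i/\rho$. By \eqref{eq:m}, up to a unit of $\Z[1/M]$,
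\begin{equation}\label{eq:unit}
m(c)=\begin{cases}c/L_i&\text{if $c$ is a wall in class $i$,}\\1&\text{if $c$ is not a wall.}\end{cases}
\end{equation}

The key to the theorem is the following inequality.

\begin{Proposition}\label{prop:key}
If $s$, $t$ and $s+t$ are regular, then $N_i(s)+N_i(t)\leq N_i(s+t)$ for every $i$.
\end{Proposition}

We first derive the theorem from it.

\subsubsection{Derivation of the theorem}
Let $\omega_i=\sum b_\rho/\rho$, the sum being over class $i$, and set
\[
f(t)=\omega_it-N_i(t)=\sum b_\rho\big(t/\rho-\fl{t/\rho}\big).
\]
This function is bounded and $L_i$-periodic. For generic $t$, the proposition gives $f(jt)\leq jf(t)$ for all $j\in\N$, and hence $f(t)\geq0$. For generic $t\in(0,L_i)$, by \eqref{eq:m},
\[
f(t)+f(L_i-t)=\sum_{\rho|L_i}b_\rho\leq1 .
\]
So $0\leq f\leq1$ at generic points. Since $N_i$ is integer-valued, right-continuous and not identically zero, $N_i(t)=\fl{t/a_i}$ with $a_i=1/\omega_i>0$. The numbers $a_i$ are walls in different classes, and so they are pairwise incommensurable.

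Comparing the two formulas for $N_i$, inductively in $\rho$, we see that $b_{a_i}=1$ and that there are no other $\rho$. By \eqref{eq:m}, $|m(c)|=c/a_i$ if $a_i|c$, and $|m(c)|=1$ if $c$ is not a wall. Thus $U_c=0$ away from the walls. At a wall, $U_c=\Z\oplus\Z$ is the direct sum of the local homologies, and only one summand has positive rank. Hence the other summands vanish. It follows that each closed orbit $z$ is of one of two kinds:
\begin{itemize}
\item $z$ is invisible, and $(\chi(z),h(z))=(0,1)$;
\item $z$ is the only visible orbit at a wall in some class $i$, with $\SH(z)=\Z\oplus\Z$ and $(\chi(z),h(z))=(1,\A(z)/a_i)$.
\end{itemize}

Let $y_i$ be the visible orbit of action $a_i$. Let $x$ be a simple orbit with a visible iterate in class $i$. Then $\log h(x^k)=\chi(x^k)\log(k\A(x)/a_i)$ for all $k$. By Lemma \ref{lem:Dold}, this means that
\[
\sum_{d|k}b_d(x)\log\big(d\A(x)/a_i\big)=0\quad\text{for all }k.
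\]
By induction on $d$, we have $b_d(x)=0$ unless $d\A(x)=a_i$. So there is exactly one $d$ with $b_d(x)\neq0$, and $x^k$ is visible if and only if $d|k$. Clearly $x^d=y_i$. Thus the visible orbits are precisely the iterates of $y_1,\dots,y_r$.

It remains to show that $r=n$. Theorem \ref{thm:CGG}(c) gives $r\geq n$. For the converse, let $z$ be a visible orbit of action $c$. By Theorem \ref{thm:CGG}(b) and \eqref{eq:supp},
\[
|n-1+2N(c)-\hmu(z)|\leq n-1 .
\]
Applying this to the iterates of $z$ gives $\hmu(z)=2c\sum_i1/a_i$. Hence
\[
\sum_{i=1}^r\big(c/a_i-\fl{c/a_i}\big)\leq n-1 .
\]
Choose $k_1,\dots,k_r\in\N$ so that the numbers $k_ia_i$ are very close to each other, and let $c$ be the smallest of them. As these numbers are distinct, the left-hand side is close to $r-1$. Therefore $r\leq n$.

Finally, over any field the bars are the intervals between consecutive elements of $\{0\}\cup\bigcup_ia_i\N$, with degrees $0,2,4,\dots$. This is the barcode of the ellipsoid. \hfill$\square$

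\subsection{Proof of Proposition \ref{prop:key}}
We keep the assumptions and notation of the previous subsection.

\subsubsection{Return times}
Call $\tau>0$ an \emph{$\eps$-return time} if there are positive integers $\ell_i=\ell_i(\tau)$ such that
\[
0<\tau-\ell_iL_i<\eps\quad\text{for }i=1,\dots,r.
\]
This is an open condition. We may and always will choose return times so that the finitely many action thresholds involved are regular.

Let $V\subset\R^r$ be the smallest rational subspace containing $\nu=(1/L_1,\dots,1/L_r)$, and let $\Gamma=V\cap\Z^r$. For a prime $p$, the ray $\R_+\nu$ is dense in $V/p\Gamma$ by Kronecker's theorem. Given $\gamma\in\Gamma$ and $\eps>0$, we can therefore find a large $\tau$ with $\tau\nu$ close to $\gamma+(\eps/2)\nu$ modulo $p\Gamma$. This $\tau$ is an $\eps$-return time with $\ell(\tau)\equiv\gamma\pmod p$.

Since the $L_i$ are pairwise incommensurable, the $r$ coordinate functions on $\Gamma$ are non-zero and pairwise non-proportional. For large $p$ the same is true on $\Gamma/p\Gamma$. Moreover, a vector space over $\F_p$ is not a union of fewer than $p$ proper subspaces. Hence, for fixed $i$, every large prime $p$ and every $\eps>0$, there are $\eps$-return times $\tau_1$ and $\tau_2$ such that
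\begin{equation}\label{eq:choice}
p\mid\ell_i(\tau_1),\qquad p\nmid\ell_{i'}(\tau_1)\ \text{ for all }i'\neq i,\qquad p\nmid\ell_i(\tau_2).
\end{equation}

The next lemma shows that multiplication by $e_\tau$ is invertible in a given range of actions, and that the bracket with $e_\tau$ distinguishes the classes.

\begin{Lemma}\label{lem:shift}
Let $G$ be a finite set of regular values. For every sufficiently large prime $p$ there is $\eps>0$ such that the following holds for every $\eps$-return time $\tau$, with $e=e_\tau$.
\begin{itemize}
\item[(a)] For $g\in G$ and $0\leq j\leq p$, we have $N(g+j\tau)=N(g)+jN(\tau)$, and $e^je_g$ generates $\SH^{g+j\tau}(\Z_{(p)})$.
\item[(b)] Suppose that $g<g'$ are in $G$ and that $(g,g')$ contains exactly one wall $c$, which is in class $i$. Let $\eta,\hat\eta$ be the basis of $\SH^{(g,g')}$ such that $\partial\eta=e_g$ and $\hat\eta$ is the image of $e_{g'}$. Then
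\[
\{e,\eta\}=\xi_c(\tau)\,e\hat\eta
\]
with $\xi_c(\tau)\in\Z_{(p)}$, and $p\mid\xi_c(\tau)$ if and only if $p\mid\ell_i(\tau)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Enlarge $G$ so that its least element $\delta$ is smaller than all actions, and consecutive elements are separated by at most one wall. Let $p$ be an odd prime not dividing $M$ and such that $c/L_i$ is a unit of $\Z_{(p)}$ for every wall $c<\max G$, where $i$ is the class of $c$. We work over $\Z_{(p)}$. By \eqref{eq:unit}, a continuation map that crosses no wall is an isomorphism.

Choose $\eps$ so that $[g,g+p\eps]$ contains no wall for $g\in G\cup\{0\}$. For such $g$ and $0\leq j\leq p$, periodicity gives
\[
N_i(g+j\tau)=N_i(g)+j\ell_iN_i(L_i)\quad\text{for all }i.
\]
This proves the formula for $N$ in (a), and also $N(p\tau)=pN(\tau)$.

In the situation of (b), the only wall in $(g+j\tau,g'+j\tau)$ is $c+j\ell_iL_i$. Thus $U^j=\SH^{(g+j\tau,g'+j\tau)}$ is free of rank two. By \eqref{eq:unit}, $\Delta$ maps an odd generator of $U^j$ to
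\begin{equation}\label{eq:coef}
(c/L_i+j\ell_i)\cdot(\text{an even generator}).
\end{equation}
The classes $\Delta e$ and $\{e,e\}$ vanish because they have odd degree. The Leibniz rule for the bracket then gives
\begin{equation}\label{eq:BV}
\Delta(e^j\eta)=e^j\Delta\eta+j\,e^{j-1}\{e,\eta\}.
\end{equation}
This identity holds over $\R$ by Proposition \ref{prop:BV}, and hence over $\Z_{(p)}$ because $U^j$ is torsion-free.

We prove by induction along $G$ that $e^pe_g$ is a generator. For $g=\delta$, the class $e_\delta$ is the unit up to sign, and the claim follows from Lemma \ref{lem:SZ}(b). Let $g<g'$ be consecutive. If there is no wall between them, the claim passes from $g$ to $g'$ by continuation.

Suppose that there is a wall between them. Since $\partial(e^p\eta)=e^pe_g$, the class $e^p\eta$ is an odd generator of $U^p$. By \eqref{eq:coef} with $j=p$, the class $\Delta(e^p\eta)$ is an even generator. By \eqref{eq:BV}, it is congruent modulo $p$ to $e^p\Delta\eta$, which is a multiple of $e^p\hat\eta$. So $e^p\hat\eta$ is a generator, and hence so is $e^pe_{g'}$. This completes the induction. For $j\leq p$, multiplication by $e^p$ factors through multiplication by $e^j$, and all the modules have rank one. This proves (a).

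By (a), the classes $e^j\eta$ and $e^j\hat\eta$ form a basis of $U^j$. In particular, $\xi=\xi_c(\tau)$ is defined and lies in $\Z_{(p)}$. Write $\Delta\eta=m\hat\eta$, where $m$ is a unit. Comparing \eqref{eq:coef} and \eqref{eq:BV}, we see that $m+j\xi$ is a unit multiple of $c/L_i+j\ell_i$ for $0\leq j\leq p$. The first expression vanishes modulo $p$ for some $j$ exactly when $p\nmid\xi$. The second does so exactly when $p\nmid\ell_i$. This proves (b).
\end{proof}

\subsubsection{The deformation}
Fix $i$, $s$ and $t$ as in the proposition, and put $J=N(s+t)+1$. Take $\delta>0$ with $2\delta$ smaller than $s$, $t$ and all actions. Let $G$ be a finite set of regular values containing $\delta$, $2\delta$, $s$, $t$ and $s+t$, whose consecutive elements are separated by at most one wall.

Choose a large prime $p>J$ and a return time $\tau_1$ satisfying \eqref{eq:choice} and the conclusions of Lemma \ref{lem:shift} for $(G,p)$. Next, choose a large prime $p'>J$ for the set $G'=G+\{0,\tau_1,\dots,J\tau_1\}$. Finally, choose a return time $\tau_2$ satisfying \eqref{eq:choice} and the conclusions of the lemma for both $(G,p)$ and $(G',p')$.

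For a pair $\beta=(\beta_1,\beta_2)$ of non-negative integers, write $|\beta|=\beta_1+\beta_2$ and $\beta\tau=\beta_1\tau_1+\beta_2\tau_2$. From now on the coefficients are real. For $g\in G$ and $|\beta|\leq J$, we have
\begin{equation}\label{eq:free}
N(g+\beta\tau)=N(g)+\beta_1N(\tau_1)+\beta_2N(\tau_2),\qquad
e_{\tau_1}^{\beta_1}e_{\tau_2}^{\beta_2}e_g\neq0 .
\end{equation}

Consider the algebra of Proposition \ref{prop:BV}. Adjoin variables $q_1,q_2$ with $\deg q_j=-2N(\tau_j)-2$, and work modulo the monomials $q^\beta$ with $|\beta|>J$. We claim that there is an element
\[
w=\sum_{1\leq|\beta|\leq J}q^\beta w_\beta,\qquad w_\beta\in F_{\beta\tau},
\]
of total degree $-2$ such that
\begin{equation}\label{eq:MC}
dw+\tfrac12\{w,w\}=0,
\end{equation}
and such that the coefficients $w_1$ and $w_2$ of $q_1$ and $q_2$ are cycles representing $e_{\tau_1}$ and $e_{\tau_2}$.

Indeed, suppose that the $w_\beta$ have been found up to some order. By the Jacobi identity, a coefficient of $\frac12\{w,w\}$ of the next order is a cycle in the corresponding $F_{\beta\tau}$. It has odd degree, and $H(F_{\beta\tau})$ is concentrated in even degree. So it is a boundary, and the induction continues.

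By \eqref{eq:MC}, the operator $D=d+\{w,\cdot\}$ satisfies $D^2=0$. It is a derivation of the product, and it preserves the spaces
\[
\tilde F_g=\bigoplus_{|\beta|\leq J}q^\beta F_{g+\beta\tau},\qquad g\in G.
\]
Let $\tilde H_g$ be the homology of $(\tilde F_g,D)$. Differentiating \eqref{eq:MC}, we see that the elements $q_j\,\partial w/\partial q_j$ are $D$-cycles of degree $-2$. Multiplication by them preserves $\tilde F_g$. Letting $X_j$ act in this way, we make $\tilde H_g$ a module over
\[
R=\R[X_1,X_2]/(X_1,X_2)^{J+1}.
\]
The continuation maps $\kappa\colon\tilde H_g\to\tilde H_{g'}$ are $R$-linear. The products $\tilde H_g\otimes\tilde H_{g'}\to\tilde H_{g+g'}$ are $R$-bilinear and commute with continuation.

The spectral sequence of the filtration by $|\beta|$ starts with $\bigoplus q^\beta H(F_{g+\beta\tau})$. This space is concentrated in even degrees, so the spectral sequence degenerates. By \eqref{eq:free}, the summand with index $\beta$ has degree $2N(g)-2|\beta|$. Hence $e_g$ lifts to a unique class $\tilde e_g\in\tilde H_g$ of degree $2N(g)$. The leading term of $X^\beta\tilde e_g$ is $q^\beta e_{\tau_1}^{\beta_1}e_{\tau_2}^{\beta_2}e_g\neq0$. Therefore \emph{$\tilde H_g$ is a free $R$-module of rank one, generated by $\tilde e_g$}.

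Let $g<g'$ be consecutive in $G$. If there is no wall between them, $\kappa\tilde e_g$ is a non-zero real multiple of $\tilde e_{g'}$. If there is a wall $c$ between them, then, for degree reasons,
\[
\kappa\tilde e_g=\lambda_c\,\tilde e_{g'},\qquad
\lambda_c=\lambda_{c,1}X_1+\lambda_{c,2}X_2 .
\]

\begin{Lemma}\label{lem:weights}
We have $\lambda_{c,j}=-\xi_c(\tau_j)$ for $j=1,2$.
\end{Lemma}

\begin{proof}
Represent $\tilde e_g$ by a $D$-cycle $v=v_0+q_1v_1+q_2v_2+\cdots$, where $v_0\in F_g$ and $v_j\in F_{g+\tau_j}$. Since $e_g$ maps to zero in $H(F_{g'})$, we have $v_0=d\eta$ for some $\eta\in F_{g'}$. This chain represents the class $\eta$ of Lemma \ref{lem:shift}(b). The class $\kappa\tilde e_g$ is represented by
\[
v-D\eta=\sum_{j=1,2}q_j\big(v_j-\{w_j,\eta\}\big)+\text{terms of higher order}.
\]
Hence $v_j-\{w_j,\eta\}$ represents $\lambda_{c,j}e_{\tau_j}e_{g'}$ in $H(F_{g'+\tau_j})$. In the quotient by $F_{g+\tau_j}$ the term $v_j$ disappears, and we get $-\{e_{\tau_j},\eta\}=\lambda_{c,j}e_{\tau_j}\hat\eta$.
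\end{proof}

\subsubsection{Divisibility}
By Lemmas \ref{lem:shift}(b) and \ref{lem:weights} and by \eqref{eq:choice}, the forms $\lambda_c$ have coefficients in $\Z_{(p)}$, and the following holds.
\begin{itemize}
\item If $c$ is in class $i$, then $p\mid\lambda_{c,1}$ and $\lambda_{c,2}$ is a unit.
\item If $c$ is in any other class, then $\lambda_{c,1}$ is a unit.
\end{itemize}
Thus all the $\lambda_c$ are non-zero, and a form of the first kind is never proportional to a form of the second kind.

For $g\in G$, let $\Phi_g$ be the product of the $\lambda_c$ over the walls $c<g$. The continuation map sends $\tilde e_\delta$ and $\tilde e_{2\delta}$ to non-zero real multiples of $\Phi_g\tilde e_g$, whenever it is defined. Since $e_\delta$ is the unit up to sign, $\tilde e_\delta^{\,2}=\pm\tilde e_{2\delta}$. Mapping this identity to $\tilde H_{s+t}$, we obtain
\[
\Phi_s\Phi_t\,\tilde e_s\tilde e_t=C\,\Phi_{s+t}\,\tilde e_{s+t}
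\]
with a real constant $C\neq0$.

Write $\tilde e_s\tilde e_t=P\,\tilde e_{s+t}$ with $P$ homogeneous. Then $\Phi_s\Phi_tP=C\,\Phi_{s+t}$ in $R$. This is an identity between homogeneous polynomials of degree $N(s+t)\leq J$, so it holds in $\R[X_1,X_2]$. The right-hand side is non-zero. By unique factorization, we may compare the numbers of linear factors proportional to forms of the first kind. This gives $N_i(s)+N_i(t)\leq N_i(s+t)$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}
In this subsection $\alpha$ is non-degenerate. Thus $N(t)$ is the number of good orbits of action at most $t$, and $\alpha$ is perfect exactly when $|z|$ is odd for all good orbits $z$.

\subsubsection*{(i) $\Rightarrow$ (iii).}
We first show that there are finitely many simple orbits.

For each $j\in\N$ there is exactly one good orbit $z_j$ of index $n-1+2j$, and there are no other good orbits. By \cite[Thm.\ 1.2]{Gu}, the ratio $\hmu(z)/\A(z)$ has the same value, say $2\omega$, for all closed orbits. (That proof uses only that $\A(z_j)$ is monotone in $j$. In our setting this holds because $\A(z_j)$ is the $j$th equivariant spectral invariant; see \cite{GG,GH}.) By \eqref{eq:mean}, $j\leq\omega\A(z_j)\leq j+n-1$. Hence
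\begin{equation}\label{eq:linear}
\omega t-n\leq N(t)\leq\omega t .
\end{equation}
A simple orbit $x$ contributes at least $\fl{t/2\A(x)}$ to $N(t)$. Therefore
\begin{equation}\label{eq:sum}
\sum_{x\text{ simple}}1/\A(x)\leq2\omega .
\end{equation}
Divide the simple orbits into classes according to the commensurability of their actions.

\emph{Each class is finite.} Over $\F_2$, every closed orbit has two-dimensional local homology. So the number of bars with an endpoint at $c>0$ is twice the number of orbits of action $c$.

Suppose that the actions of $J$ simple orbits have a common multiple $t_0$; we may take $t_0>2B$. For each $l\in\N$, at least $2J$ bars have an endpoint at $lt_0$. Their other endpoints lie in
\[
I_l=[lt_0-B,\,lt_0+B]\setminus\{lt_0\}.
\]
Hence at least $J$ closed orbits have action in $I_l$.

For a simple orbit $x$, average over $l=1,\dots,K$ the number of its iterates with action in $I_l$. The sets $I_l$ are disjoint, so this average is at most $2t_0/\A(x)$. As $K\to\infty$, it tends to a limit that is at most $2B/\A(x)$. Indeed, if $t_0/\A(x)$ is irrational, the limit equals $2B/\A(x)$ by equidistribution. If $t_0\Z+\A(x)\Z=g\Z$, it equals $2\fl{B/g}\,g/\A(x)$. By \eqref{eq:sum} and dominated convergence, $J\leq4B\omega$.

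\emph{There are finitely many classes.} Let $N_i(t)$ count the good iterates of the orbits in the $i$th class, and let $\omega_i=\lim N_i(t)/t>0$. By \eqref{eq:sum} and dominated convergence, $\sum\omega_i=\omega$. Fix $L>0$ and put
\[
Y_i(t)=N_i(t+L)-N_i(t),\qquad Y=\sum_iY_i .
\]
Means and variances will refer to averaging over $t\in[0,\infty)$. By \eqref{eq:linear}, $|Y-\omega L|\leq n$. The tail $\sum_{i>r}Y_i$ is non-negative and bounded by $\omega L+n$, and its mean tends to zero as $r\to\infty$. Hence its mean square also tends to zero.

The functions $Y_i$ are periodic step functions with pairwise incommensurable periods, so they are uncorrelated. It follows that $\sum_i\Var Y_i\leq n^2$. Since $Y_i$ is integer-valued with mean $\omega_iL$, its variance is at least $\phi(1-\phi)$, where $\phi$ is the fractional part of $\omega_iL$. The mean of this lower bound over $L$ is $1/6$. Hence there are at most $6n^2$ classes.

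We have shown that $\alpha$ has finitely many simple orbits. A simple orbit $x$ is good, so $\mu(x)\geq n+1$. Then $r_x\geq2$ and $\mu(x^k)\geq\mu(x)$ by \eqref{eq:iter}. Thus $\alpha$ is dynamically convex, and Theorem \ref{thm:visible} applies.

Every closed orbit is visible, and hence is an iterate of one of $y_1,\dots,y_n$. So these are the simple orbits. No orbit is bad, because $\SH(y_i^k)=\Z\oplus\Z$, and so the $y_i$ are even. By Theorem \ref{thm:CGG}(b), $|y_i^k|=2N(ka_i)-1$, which is the index formula in (iii).

\subsubsection*{(iii) $\Rightarrow$ (ii) and (iii) $\Rightarrow$ (iv).}
The index formula shows that $\alpha$ is dynamically convex. This gives (ii), and Theorem \ref{thm:CGG}(a) gives (iv).

\medskip
The two remaining implications use the following observation.

\begin{Lemma}\label{lem:bars}
Let $\F$ be a field of characteristic different from two, in which the multiplicities of all orbits of action $c$ are non-zero. Assume that $\Delta=0$ on $\SH^{c\pm\eps}(\F)$ for small $\eps>0$. Then the bars beginning at $c$ are in bijection with the good orbits $z$ of action $c$ and have degrees $|z|+1$. The bars ending at $c$ are also in bijection with these orbits and have degrees $|z|-1$.
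\end{Lemma}

\begin{proof}
The space $U=\SH^{(c-\eps,c+\eps)}(\F)$ has the basis $\check z,\hat z$, where $z$ runs over these good orbits. Both the kernel and the image of $\Delta$ on $U$ equal the span $\hat U$ of the classes $\hat z$. By assumption, the image of $\SH^{c+\eps}(\F)$ in $U$ lies in $\ker\Delta$, and $\partial$ vanishes on the image of $\Delta$. By exactness of \eqref{eq:les}, the cokernel of $\kappa$ is $\hat U$, and $\partial$ identifies $U/\hat U$ with the kernel of $\kappa$.
\end{proof}

\subsubsection*{(iv) $\Rightarrow$ (i).}
The operator $\Delta$ vanishes on a one-dimensional graded space, so Lemma \ref{lem:bars} applies over $\Q$ at every $c$. The first bar has degree zero. By induction on the action, all bars have even degree, and $|z|$ is odd for all good orbits $z$.

\subsubsection*{(ii) $\Rightarrow$ (i).}
Suppose that $\alpha$ is not perfect. A good iterate has the same parity as its simple orbit, so there is a simple orbit $x_0$ with $|x_0|$ even. We will find a good orbit of index $n$.

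Call $\hmu(z)/\A(z)$ the \emph{slope} of $z$; there are finitely many slopes. Fix $L>(n+1)B+\A(x_0)$ such that $\sigma(L-B)\geq2n$ for every positive slope $\sigma$. Fix an integer $l_0$ with $l_0\A(x)>L+1$ for all simple orbits $x$.

\emph{Step 1: index recurrence.} The following is an elementary form of the common index jump of \cite{LZ}; cf.\ \cite{GG}. An \emph{$\eps$-recurrence} is a number $\tau$ together with even integers $k_x$, one for each simple orbit $x$, such that $|\tau-k_x\A(x)|<\eps$ and every $k_x\theta_{x,j}$ is within $\eps$ of an integer. By the recurrence of linear flows on tori, the set of such $\tau$ has bounded gaps.

Fix a small $\eps>0$. By \eqref{eq:iter}, for every $\eps$-recurrence and every simple orbit $x$ of slope $\sigma$,
\begin{equation}\label{eq:rec}
\mu(x^{k_x+l})=d_\sigma+\mu(x^l)\quad\text{for }1\leq l\leq l_0.
\end{equation}
Here $d_\sigma$ is an even integer within distance less than $1/2$ of both $\hmu(x^{k_x})$ and $\sigma\tau$. In particular, it depends only on $\sigma$ and $\tau$.

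\emph{Step 2: a recurrence at which $\Delta$ vanishes.} Choose an $\eps/2$-recurrence $(\tau_0,k^0)$ with $\tau_0>L+1$ and all $k^0_x>l_0$. Choose an odd prime $p$ greater than all the numbers $k^0_x+l_0$.

Every bar alive at $t$ begins in $[t-B,t]$, and such an interval contains the actions of a bounded number of orbits. So $\dim\SH^t(\F_p)$ is bounded and attains its maximum on some open interval $I$. By Lemma \ref{lem:SZ}(a), it is maximal at all regular points of the intervals $p^jI$, whose lengths tend to infinity. Hence there is an arbitrarily large $\tau_1$, part of an $\eps/2p$-recurrence $(\tau_1,k^1)$, such that $[\tau_1,\tau_1+(\tau_0+L+1)/p]$ lies in one of these intervals. Then
\[
\tau=\tau_0+p\tau_1,\qquad k_x=k_x^0+pk_x^1
\]
is an $\eps$-recurrence.

For regular $t\in[\tau-L-1,\tau+L+1]$, the dimension is maximal at $t/p$, and therefore also at $t$. By Lemma \ref{lem:SZ}(a), $\Delta=0$ on $\SH^t(\F_p)$. Moreover, every orbit with action in $[\tau-L,\tau+L]$ has the form $x^{k_x+l}$ with $|l|\leq l_0$, and its multiplicity is prime to $p$. Thus Lemma \ref{lem:bars} applies over $\F_p$ at every $c\in[\tau-L,\tau+L]$.

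\emph{Step 3: following the bars.} Some odd iterate of $x_0$ has action in $[\tau-L,\tau+L]$. Starting from it, we follow bars forwards and backwards using Lemma \ref{lem:bars}. We obtain good orbits $z_0,\dots,z_m$ with actions in $[\tau-L,\tau+L]$ and with $|z_j|$ even, such that
\begin{gather*}
\mu(z_{j+1})=\mu(z_j)+2,\qquad 0<\A(z_{j+1})-\A(z_j)\leq B,\\
\A(z_0)<\tau-L+B,\qquad \A(z_m)>\tau+L-B .
\end{gather*}
Since $\tau$ is large, \eqref{eq:mean} forces all the $z_j$ to have the same slope $\sigma$. We have $m\geq2n$ and
\[
\sigma\big(\A(z_m)-\A(z_0)\big)\geq2m-2(n-1),
\]
so $\sigma>0$. By \eqref{eq:mean} and the choice of $L$,
\[
\mu(z_0)<d_\sigma+n<\mu(z_m).
\]
All three numbers have the parity of $n$. Hence $\mu(z_j)=d_\sigma+n$ for some $j$.

Write $z_j=x^{k_x+l}$. By \eqref{eq:mean}, $\hmu(z_j)\geq d_\sigma+1>\hmu(x^{k_x})$, so $1\leq l\leq l_0$. By \eqref{eq:rec}, $\mu(x^l)=n$. The orbit $x^l$ is good, because $z_j$ is good and $k_x$ is even. This contradicts (ii) and completes the proof of Theorem \ref{thm:main}. \hfill$\square$

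\begin{Remark}
The proof that $\sigma>0$ uses neither the parity of $|x_0|$ nor the hypothesis on orbits of index $n$. Hence every closed orbit of a non-degenerate flow on $(S^{2n-1},\xi_{std})$ with finitely many simple closed orbits has positive mean index. Orbits of negative mean index were excluded earlier in \cite{CGG2}.
\end{Remark}

\end{document}
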